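\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\CO}{\mathcal O}
\newcommand{\CF}{\mathcal F}
\newcommand{\CL}{\mathcal L}
\newcommand{\CV}{\mathcal V}
\newcommand{\CW}{\mathcal W}
\newcommand{\sub}{\subseteq}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{exmps}[equation]{Examples}

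\title[Non-uniform subgroup growth in Heisenberg groups]
{Non-uniform subgroup growth in Heisenberg groups over number rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a number field of degree $n$ and let $H(\CO_K)$ be the
Heisenberg group over its ring of integers. We show that there is an
integer $m$ such that, for all large $n$, the number of subgroups of
index $p^m$ in $H(\CO_K)$ is not given by finitely many polynomials
in $p$, even on the primes that split completely in $K$. This
disproves the uniformity conjecture of F.~Grunewald, D.~Segal and
G.~Smith for free nilpotent groups over number rings.
\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

Let $\Gamma$ be a finitely generated nilpotent group and let
$a_N(\Gamma)$ be the number of its subgroups of index $N$. The
subgroup zeta function of $\Gamma$ is the product over all primes $p$
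of the factors
\[
\zeta_{\Gamma,p}(s) = \sum_{m \ge 0} a_{p^m}(\Gamma)\, p^{-ms}.
\]
Counting only normal subgroups gives the normal zeta function. In
\cite{GSS}, F.~Grunewald, D.~Segal and G.~Smith proved that the
factors of both functions are rational in $p^{-s}$. The factors are
called \emph{uniform} on a set of primes if there is $W \in \QQ(X,Y)$
such that they equal $W(p,p^{-s})$ for almost all $p$ in that set.
They are \emph{finitely uniform} if finitely many such $W$ suffice.

Let $F_{c,d}$ be the free nilpotent group of class $c$ on $d$
generators, and let $F_{c,d}(\CO_K)$ be its extension of scalars to
the ring of integers of a Galois number field $K$. The
\emph{uniformity conjecture} \cite[p.~188]{GSS}, see also
\cite[\S 1]{CSV}, predicts that the factors of both zeta functions of
$F_{c,d}(\CO_K)$ are uniform on the unramified primes of any given
inertia degree. The first non-abelian case is $F_{2,2} = H$, where
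$H(R)$ is the group of upper unitriangular $3 \times 3$ matrices over
a ring $R$.

The conjecture was proved in \cite{GSS} for $K = \QQ$ and $c = 2$,
and for the normal zeta function of $H(\CO_K)$; M.~Schein and C.~Voll
\cite{SV} gave explicit formulas in the latter case. A.~Carnevale,
Schein and Voll \cite{CSV} proved it for normal zeta functions when
$c = 2$, for all $d$ and $K$. The subgroup zeta functions of $H(\ZZ)$
and $H(\ZZ)^2$ are known explicitly and are uniform, see \cite{dSW}.
For nilpotent groups in general, finite uniformity was disproved by
M.~du~Sautoy \cite{dS1,dS2}, using a group whose presentation encodes
an elliptic curve as the Pfaffian of a $6 \times 6$ matrix of linear
forms. That group is not of the form $F_{c,d}(\CO_K)$.

\medskip

In this paper we show that the conjecture is false for the subgroup
zeta function of the Heisenberg group. The failure is visible in a
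single coefficient.

\begin{thm}
\label{T:main}
There are positive integers $m$ and $n_0$ with the following property.
If $K$ is a number field of degree $n \ge n_0$, then there are no
$R_1,\dots,R_u \in \QQ(X)$ such that
\[
a_{p^m}(H(\CO_K)) \in \{R_1(p),\dots,R_u(p)\}
\]
for almost all primes $p$ that split completely in $K$. The same is
true with $H(\ZZ)^n$ in place of $H(\CO_K)$.
\end{thm}

\begin{cor}
\label{C:conj}
If $K$ is a number field of degree at least $n_0$, then the factors of
the subgroup zeta function of $H(\CO_K)$ are not finitely uniform on
the primes that split completely in $K$. In particular, the uniformity
conjecture fails for $c = d = 2$ and every Galois number field of
sufficiently large degree.
\end{cor}

No curve occurs in the definition of these groups. Instead, all
elliptic curves over $\FF_p$ contribute together, and the obstruction
to uniformity comes from traces of Hecke operators on cusp forms for
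$\SL_2(\ZZ)$.

\medskip

The proof shares the idea of a division into types with the argument by which S.~M.~Goodwin and
G.~R\"ohrle \cite{GR}, building on work of J.~Alperin \cite{A}, counted
the orbits of a parabolic subgroup acting on $\GL_n(q)$ by conjugation.
They exchange the order of a count to obtain a sum over conjugacy
classes of matrices. They then use normal forms to divide the classes
into finitely many types, independent of $q$, on each of which the
summand is a single polynomial in $q$. We take two similar steps, but
use them to isolate the one type on which this last property fails.

Here is an outline. At a completely split prime we have to count the
open subgroups of $H(\ZZ_p)^n$. Letting $n$ vary separates these
subgroups according to the index of their intersection with the centre.
We show in Section \ref{s:subgroups} that, if Theorem \ref{T:main} were
false, then a certain weighted count $\Theta(n,p)$, coming from index
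$p^3$, would be uniform in a weak sense for every $n$. Exchanging the
order of summation expresses $\Theta(n,p)$ as a linear combination of
power sums
\[
\sum_{\xi} w(\xi)^n,
\]
where $\xi$ runs over the alternating $6 \times 6$ matrices with
entries in an abelian group of order at most $p^3$.

In Section \ref{s:types} we divide these matrices into types. With one
exception, $w(\xi)$ is constant on each type and is a Laurent polynomial
in $p$. The exceptional type consists of the matrices of linear forms
whose Pfaffian is a smooth plane cubic; we count these by diagonalizing
a pencil. Unlike in \cite{GR}, the sizes of the other types are not
needed, because their contributions satisfy a linear recurrence in $n$
and so can be eliminated. What remains is a moment of the number of
points on an elliptic curve over $\FF_p$, and in Section \ref{s:proof}
the trace formula yields a contradiction.

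\medskip

We have not determined $m$ or $n_0$. The argument needs fields of large
degree, so it does not decide the special case $K = \QQ$, $c \ge 3$ of
the conjecture. Nor does it apply to normal zeta functions. Background
on zeta functions of groups can be found in \cite{dSW}.

\section{Notation}
\label{s:notn}

Throughout, $p$ is a prime, and ``almost all'' means all but finitely
many. We put $D = \QQ_p/\ZZ_p$, and write $\mathbf e(x) = \exp(2\pi i x)$
for $x \in D$. If $A$ is a finite abelian $p$-group, then
$\hat A = \Hom(A,D)$, and $\Alt(A)$ is the group of alternating
$6 \times 6$ matrices with entries in $A$; it has order $|A|^{15}$. We put
$J = \left(\begin{smallmatrix} 0 & 1 \\ -1 & 0 \end{smallmatrix}\right)$
and normalize the Pfaffian by $\Pf \diag(J,J,J) = 1$. For odd $p$, the
quadratic character of $\FF_p$ is denoted by $\chi$, with $\chi(0) = 0$.

\smallskip

Let $\CF$ be the set of $\QQ$-valued functions defined at almost all
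primes, two functions being identified if they agree at almost all
primes. Evaluation at $X = p$ makes $\CF$ a vector space over $\QQ(X)$.
We call $\varphi \in \CF$ \emph{virtually uniform} if there are a number
field $M$ and $R_1,\dots,R_u \in \QQ(X)$ such that
$\varphi(p) \in \{R_1(p),\dots,R_u(p)\}$ for almost all $p$ that split
completely in $M$. Passing to a compositum shows that these functions
form a $\QQ(X)$-subspace $\CV$ of $\CF$.

\smallskip

For an elliptic curve $E$ over $\FF_p$ we put $a_E = p+1-|E(\FF_p)|$.
For a function $\varphi$ of an integer variable $a$, we write
\[
\langle \varphi(a) \rangle_p = \sum_E \frac{\varphi(a_E)}{|\Aut E|},
\]
where $E$ runs over the elliptic curves over $\FF_p$ up to
$\FF_p$-isomorphism, and $\Aut E$ is the group of $\FF_p$-automorphisms
fixing the origin. Define $U_j \in \ZZ[X,Y]$ by $U_0 = 1$, $U_1 = Y$ and
$U_{j+1} = YU_j - XU_{j-1}$. As a polynomial in $Y$, $U_j$ is monic of
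degree $j$. Let $S_k$ be the space of cusp forms of weight $k$ for
$\SL_2(\ZZ)$, and let $t_k(p)$ be the trace of the Hecke operator $T_p$
on $S_k$. We use the Eichler--Selberg trace formula in the form due to
B.~Birch \cite{B} and Y.~Ihara \cite{I}: for $p \ge 5$,
\begin{equation}
\label{e:trace}
\langle U_j(p,a) \rangle_p =
\begin{cases}
p & \text{if $j = 0$;} \\
0 & \text{if $j$ is odd;} \\
-1-t_{j+2}(p) & \text{if $j \ge 2$ is even.}
\end{cases}
\end{equation}
Recall that $S_k \ne 0$ for $k = 12$ and for all even $k \ge 16$, and
that $S_k = 0$ otherwise.

\section{The subgroups of $H(\ZZ_p)^n$}
\label{s:subgroups}

Let $G = H(\ZZ_p)^n$, and let $\sigma_m(n,p)$ be the number of open
subgroups of index $p^m$ in $G$. The group $G$ is the pro-$p$ completion
of $H(\ZZ)^n$. It is also the pro-$p$ completion of $H(\CO_K)$ if $K$ has
degree $n$ and $p$ splits completely in $K$. In a nilpotent group, a
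subgroup of $p$-power index contains a normal subgroup of $p$-power
index. Hence $\sigma_m(n,p)$ equals $a_{p^m}$ of either group, and
Theorem \ref{T:main} follows once we find $m$ such that
$\sigma_m(n,\cdot) \notin \CV$ for all large $n$.

The centre of $G$ is $Z = \ZZ_p^n$, the quotient $G/Z$ is
$L = (\ZZ_p^2)^n$, and the commutator map $L \times L \to Z$ sends
$(x,x')$ to $(\det(x_i,x_i'))_i$. For $c \in D^n$ we define an
alternating form on $L$ by
\[
\beta_c(x,x') = \sum_{i=1}^n c_i \det(x_i,x_i') \in D.
\]
Let $C$ be a finite subgroup of $D^n$. A subset of $L$ is
\emph{$C$-isotropic} if $\beta_c$ vanishes on all pairs of its elements
for all $c \in C$. By a lattice we mean an open subgroup of $L$. We put
\[
Z_C(t) = \sum_{\Lambda} t^{\log_p [L:\Lambda]}, \qquad
P_C(t) = Z_C(t) \prod_{i=0}^{2n-1} (1-p^it),
\]
where $\Lambda$ runs over the $C$-isotropic lattices.

An open subgroup $U$ of $G$ determines the lattice $\Lambda = UZ/Z$ and
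the finite subgroup $C$ of $D^n$ whose annihilator $C^\perp$ in $Z$ is
$U \cap Z$. Its index is $[L:\Lambda]\,|C|$. Conversely, given $\Lambda$
and $C$, let $\tilde\Lambda$ be the preimage of $\Lambda$ in $G$. The
subgroups $U$ giving rise to $(\Lambda,C)$ correspond to the closed
complements of $Z/C^\perp$ in $\tilde\Lambda/C^\perp$. As $\Lambda$ is a
free $\ZZ_p$-module, complements exist precisely when
$\tilde\Lambda/C^\perp$ is abelian, that is, when $\Lambda$ is
$C$-isotropic. In that case there are
$|\Hom(\Lambda,Z/C^\perp)| = |C|^{2n}$ of them. This standard argument,
cf.\ \cite{GSS}, gives
\begin{equation}
\label{e:zeta}
\prod_{i=0}^{2n-1} (1-p^it) \sum_{m \ge 0} \sigma_m(n,p)\, t^m
= \sum_{C} (p^{2n}t)^{\log_p |C|} P_C(t).
\end{equation}

The \emph{support} of a subset of $D^n$ is the set of $i$ such that one
of its elements has non-zero $i$th coordinate. The use of M\"obius
inversion in the next lemma follows P.~Hall \cite{H} and A.~Mann
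\cite{M}.

\begin{lem}
\label{L:PC}
Let $C \le D^n$ have order $p^b$ and support of size $l$.
\begin{enumerate}
\item[(i)] $P_C(t)$ is a polynomial of degree at most $2nb$ with integer
coefficients.
\item[(ii)] For $j \ge 1$, the value $P_C(p^{-j})$ is the probability
that $j$ independent Haar random elements of $L$ form a $C$-isotropic
set.
\item[(iii)] $P_C(t)$ does not change if the coordinates outside the
support of $C$ are deleted.
\item[(iv)] The coefficient of $t^r$ in $P_C(t)$ is zero if $l > rb$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\CL$ be the finite poset of lattices containing $p^bL$. A subset
$S$ of $L$ is $C$-isotropic if and only if the lattice generated by $S$
and $p^bL$ is. So M\"obius inversion in $\CL$ gives integers $\nu(M)$,
for $M \in \CL$, such that $\sum_{M \supseteq S} \nu(M)$ is $1$ if $S$ is
$C$-isotropic and $0$ otherwise. The sublattices of any $M$, counted by
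their index in $M$, have generating function
$\prod_{i=0}^{2n-1}(1-p^it)^{-1}$. Therefore
\[
P_C(t) = \sum_{M \in \CL} \nu(M)\, t^{\log_p [L:M]}.
\]
This proves (i). It also proves (ii), because $j$ random elements all
lie in $M$ with probability $[L:M]^{-j}$. Part (iii) follows, since a
polynomial is determined by its values at the points $p^{-j}$.

For (iv), let $c \in C$ and let $o_i$ be the order of $c_i$. The form
$\beta_c$ induces a non-degenerate form on a quotient of $L$ of order
$\prod_i o_i^2$. Hence a $C$-isotropic lattice has index at least
$\prod_i o_i$. If there is such a lattice of index at most $p^r$, then
the support of each $c \in C$ has size at most $r$. As $C$ is generated
by at most $b$ elements, this forces $l \le rb$. So if $l > rb$, then
$Z_C(t)$ and $P_C(t)$ are divisible by $t^{r+1}$.
\end{proof}

Let $\psi_{b,l,r}(p)$ be the coefficient of $t^r$ in $\sum_C P_C(t)$,
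where $C$ runs over the subgroups of $D^l$ of order $p^b$ with support
$\{1,\dots,l\}$. For $l = 0$ this sum is $1$ if $b = 0$, and is empty
otherwise. By Lemma \ref{L:PC}, the coefficient of $t^m$ in
\eqref{e:zeta} is
\begin{equation}
\label{e:Bm}
B_m(n,p) = \sum_{b=0}^m \sum_{l=0}^{m^2}
\binom{n}{l} p^{2nb}\, \psi_{b,l,m-b}(p).
\end{equation}
The range of summation depends on neither $n$ nor $p$. We define
\begin{equation}
\label{e:Theta}
\Theta(n,p) = \sum_{\substack{C \le D^n \\ |C| = p^3}} P_C(p^{-6})
= \sum_{l=0}^n \sum_{r=0}^{6l} \binom{n}{l} p^{-6r}\, \psi_{3,l,r}(p).
\end{equation}

\begin{prop}
\label{P:reduce}
Suppose that $\Theta(n,\cdot) \notin \CV$ for some $n \ge 1$. Then there
is $m$ such that $\sigma_m(n,\cdot) \notin \CV$ for all sufficiently
large $n$.
\end{prop}

\begin{proof}
By \eqref{e:Theta}, some $\psi_{b,l,r}$ is not in $\CV$. Let $m$ be the
least value of $b+r$ for which this happens. Then
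$B_{m'}(n,\cdot) \in \CV$ for all $m' < m$ and all $n$. So
$\sigma_m(n,\cdot) \equiv B_m(n,\cdot)$ modulo $\CV$, by \eqref{e:zeta}.

Choose a $\QQ(X)$-linear map $\lambda : \CF \to \QQ(X)$ that vanishes on
$\CV$ but not on all the functions $\psi_{b,l,m-b}$ occurring in
\eqref{e:Bm}. After scaling $\lambda$, we may assume that its values on
these functions are polynomials, of degree at most $\delta$ say. Then
\[
\lambda(B_m(n,\cdot)) = \sum_{b=0}^m X^{2nb} \pi_b(X,n),
\quad \text{where} \quad
\pi_b(X,Y) = \sum_{l=0}^{m^2} \binom{Y}{l} \lambda(\psi_{b,l,m-b}).
\]
The polynomials $\binom{Y}{l}$ are linearly independent, so some $\pi_b$
is non-zero. Take the largest such $b$. For large $n$ we have
$\pi_b(X,n) \ne 0$ and $2n > \delta$. The corresponding term then has
degree at least $2nb$ in $X$, while the other terms have degree at most
$2n(b-1)+\delta < 2nb$. Hence $\lambda(B_m(n,\cdot)) \ne 0$.
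\end{proof}

We now rewrite $\Theta(n,p)$ as a sum over matrices. Let $A$ be a finite
abelian $p$-group. For $\xi \in \Alt(A)$ and $\eta \in \hat A$, applying
$\eta$ to the entries of $\xi$ gives a matrix $\eta(\xi)$, which we view
as a homomorphism $\ZZ_p^6 \to D^6$. We put
\[
w(\xi) = \sum_{\eta \in \hat A} \frac{1}{|\im \eta(\xi)|}.
\]

\begin{prop}
\label{P:fourier}
There are rational numbers $\gamma_A$, independent of $n$, such that
\[
\Theta(n,p) = \sum_A \gamma_A |A|^{-15} \sum_{\xi \in \Alt(A)} w(\xi)^n
\]
for all $n \ge 1$, where $A$ runs over the abelian $p$-groups of order at
most $p^3$ up to isomorphism. For $A = \FF_p^3$ we have
$\gamma_A = |\GL_3(\FF_p)|^{-1}$.
\end{prop}

\begin{proof}
Put $T_A = \sum_{\eta} P_{\eta(A)}(p^{-6})$, the sum being over all
$\eta = (\eta_1,\dots,\eta_n)$ in $\Hom(A,D^n) = \hat A^n$. Inverting
over the kernel of $\eta$ gives
\[
\sum_{C \le D^n,\; C \cong A} P_C(p^{-6})
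= \frac{1}{|\Aut A|} \sum_{A' \le A} \mu(0,A')\, T_{A/A'},
\]
where $\mu$ is the M\"obius function of the subgroup lattice of $A$.
Summing over the three groups $A$ of order $p^3$, we obtain
$\Theta(n,p) = \sum_A \gamma_A T_A$ with $\gamma_A$ as stated.

It remains to compute $T_A$, for which we use Lemma \ref{L:PC}(ii). Six
elements of $L$ are given by column vectors $y_i,z_i \in \ZZ_p^6$, for
$1 \le i \le n$, the $i$th component of the $u$th element being
$(y_{iu},z_{iu})$. They form an $\eta(A)$-isotropic set if and only if
\[
\sum_{i=1}^n (y_{iu}z_{iv} - y_{iv}z_{iu})\, \eta_i = 0 \quad
\text{in $\hat A$, for all $u < v$.}
\]
By orthogonality of characters, the indicator function of this event is
\[
|A|^{-15} \sum_{\xi \in \Alt(A)} \prod_{i=1}^n
\mathbf e\bigl(y_i^{\mathsf T} \eta_i(\xi) z_i\bigr).
\]
The average of the $i$th factor over $y_i$ is $1$ if $\eta_i(\xi)z_i = 0$
and is $0$ otherwise. So its average over $y_i$ and $z_i$ is
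$|\im \eta_i(\xi)|^{-1}$. Summing over $\eta_1,\dots,\eta_n$ gives
$T_A = |A|^{-15} \sum_\xi w(\xi)^n$.
\end{proof}

\section{The types of alternating matrices}
\label{s:types}

For $A = \FF_p^b$, an element $\xi$ of $\Alt(A)$ is a tuple
$(\xi_1,\dots,\xi_b)$ in $\Alt(\FF_p)^b$. Writing
$\xi(c) = \sum_i c_i\xi_i$, we have
\begin{equation}
\label{e:welem}
w(\xi) = 1 + (p-1) \sum_{c \in \PP^{b-1}(\FF_p)} p^{-\rk \xi(c)}.
\end{equation}
We say that $\xi$ is \emph{smooth} if $A = \FF_p^3$ and the cubic form
$\Pf(x\xi_1+y\xi_2+z\xi_3)$ defines a smooth plane cubic. We first show
that the remaining matrices fall into finitely many types, independent
of $p$, on each of which $w$ is constant.

\begin{prop}
\label{P:types}
There is a finite set $\CW \sub \QQ[X,X^{-1}]$ with the following
property. If $p$ is a prime, $A$ is an abelian $p$-group of order at most
$p^3$, and $\xi \in \Alt(A)$ is not smooth, then $w(\xi) = R(p)$ for some
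$R \in \CW$.
\end{prop}

\begin{proof}
If $A = 0$, then $w(\xi) = 1$. There are three other cases.

First let $A = \FF_p^b$ with $1 \le b \le 3$. By \eqref{e:welem}, $w(\xi)$
is determined by the numbers of rational points on the loci
$Y_r = \{c \in \PP^{b-1} \mid \rk \xi(c) \le r\}$, for $r = 0,2,4$. The
locus $Y_r$ is cut out by Pfaffians, which are forms of degree $r/2+1$.
If $b \le 2$, then $Y_r$ is either $\PP^{b-1}$ or has at most three
points. Suppose that $b = 3$ and $Y_r \ne \PP^2$. As $\xi$ is not smooth,
the irreducible components of $Y_r$ over $\overline\FF_p$ are at most four
points and at most three curves, each curve being a line, a smooth conic
or a singular cubic. Such a curve has $p$, $p+1$ or $p+2$ rational points
if it is defined over $\FF_p$. Otherwise, its rational points lie on a
conjugate curve. By B\'ezout's theorem, it follows that
$|Y_r(\FF_p)| = ep+e'$, where $0 \le e \le 3$ and $|e'|$ is bounded by an
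absolute constant. Thus there are finitely many possibilities for
$w(\xi)$ as a Laurent polynomial in $p$.

Next let $A = \ZZ/p^e$ with $e = 2$ or $3$. Then
$w(\xi) = \sum_{c \in \ZZ/p^e} |\im c\xi|^{-1}$. The order of $\im c\xi$
is a power of $p$ whose exponent depends only on the valuation of $c$ and
on the exponents in the Smith normal form of $\xi$. There are finitely
many choices for these, and the number of $c$ of given valuation is a
polynomial in $p$.

Finally let $A = \ZZ/p^2 \times \FF_p$ and write $\xi = (\xi_1,\xi_2)$.
Then
\[
w(\xi) = \sum_{c_1 \in \ZZ/p^2} \sum_{c_2 \in \FF_p}
|\im (c_1\xi_1 + pc_2\xi_2)|^{-1},
\]
the matrices being taken over $\ZZ/p^2$. The terms with $p \mid c_1$ add
up to the value of $w$ at the reduction of $\xi$ in $\Alt(\FF_p^2)$, which
is covered by the first case. The other terms add up to
\[
p(p-1) \sum_{c \in \FF_p} |\im(\xi_1 + pc\xi_2)|^{-1}.
\]
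Apply row and column operations to bring $\xi_1$ to the form
$\diag(I_r,pM)$, where $M$ is a matrix over $\FF_p$. Apply the same
operations to $\xi_2$, and let $M'$ be the lower right block of the
result. The off-diagonal blocks of $\xi_1+pc\xi_2$ are now divisible by
$p$, so clearing them does not change the lower right block. Hence the
image has order $p^{2r+\rk(M+cM')}$. For all but at most six
$c \in \FF_p$, the rank of $M+cM'$ is the generic rank of this pencil. So
again there are only finitely many possibilities.
\end{proof}

Now let $\xi$ be smooth, and suppose that its Pfaffian cubic has $p+1-a$
rational points. At a point where $\xi(c)$ has rank at most $2$, all the
Pfaffians of order $4$ vanish, and hence so do the partial derivatives of
the cubic. Thus the rank is $4$ on the cubic and $6$ off it, and
\eqref{e:welem} becomes
\begin{equation}
\label{e:wsmooth}
w(\xi) = w_0(p) - w_1(p)\,a,
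\end{equation}
where
\[
w_1 = (X-1)(X^2-1)X^{-6}, \qquad w_0 = 1 + (X^3-1)X^{-6} + (X+1)w_1.
\]

Next we count the smooth matrices with a given Pfaffian. Such matrices
are described by A.~Beauville \cite{Be} in terms of vector bundles of rank
two; we give a direct count.

\begin{prop}
\label{P:pfaffian}
Let $p \ge 17$ and let $f \in \FF_p[x,y,z]$ be a cubic form defining a
smooth curve $E$ with $p+1-a$ rational points. Then the number of
$\xi \in \Alt(\FF_p^3)$ with $\Pf(x\xi_1+y\xi_2+z\xi_3) = f$ is
\[
|\SL_6(\FF_p)|\, \frac{p^2-a}{p^2-1}.
\]
\end{prop}

\begin{proof}
By Hasse's bound, $E$ has at least ten rational points. Fix one of them,
$O$. For at most five of the other rational points $O'$ is the line $OO'$
tangent to $E$ at $O$ or at $O'$. So some line meets $E$ in three distinct
rational points. The required number is unaffected by a linear change of
variables. It is also unaffected by scaling $f$, since
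$\Pf(g^{\mathsf T}\xi g) = \det(g) \Pf(\xi)$. We may therefore assume that
\[
f(x,y,0) = (x+\alpha_1y)(x+\alpha_2y)(x+\alpha_3y),
\]
with $\alpha_1,\alpha_2,\alpha_3 \in \FF_p$ distinct.

Suppose that $\Pf(x\xi_1+y\xi_2) = f(x,y,0)$. Then $\xi_1$ is invertible.
Each $\xi_2-\alpha_i\xi_1$ is alternating and singular, so its kernel has
dimension at least $2$. Hence $\xi_1^{-1}\xi_2$ is diagonalizable with
three eigenspaces of dimension $2$, and these are mutually orthogonal for
$\xi_1$. It follows that such pairs $(\xi_1,\xi_2)$ form a single
$\SL_6(\FF_p)$-orbit, represented by
\[
\xi_1 = \diag(J,J,J), \qquad \xi_2 = \diag(\alpha_1J,\alpha_2J,\alpha_3J).
\]
The stabilizer is $\SL_2(\FF_p)^3$. We fix this pair and count the
choices for $\xi_3$.

Write the diagonal $2 \times 2$ blocks of $\xi_3$ as $\beta_iJ$, and the
blocks in positions $(2,3)$, $(3,1)$, $(1,2)$ as $JB_1$, $JB_2$, $JB_3$.
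Put $\ell_i = x+\alpha_iy+\beta_iz$. Expanding the Pfaffian gives
\begin{equation}
\label{e:expand}
\Pf(x\xi_1+y\xi_2+z\xi_3) = \ell_1\ell_2\ell_3
- z^2(d_1\ell_1+d_2\ell_2+d_3\ell_3) + \theta z^3,
\end{equation}
where $d_i = \det B_i$ and $\theta = \tr(B_1B_2B_3)$. The three forms
$\prod_{j \ne i}(x+\alpha_jy)$ are a basis of the binary quadratic forms.
So the terms of $f$ that are linear in $z$ determine the $\beta_i$
uniquely. The condition that \eqref{e:expand} equals $f$ then prescribes
the linear form $\theta z - \sum_i d_i\ell_i$. Since $\ell_1,\ell_2,z$ are
linearly independent, the solutions $(d_1,d_2,d_3,\theta)$ form an affine
line, which we parameterize as $(d_1(u),d_2(u),d_3(u),\theta(u))$. Each
$d_i(u)$ has degree exactly $1$ in $u$, because any two of the $\ell_i$
together with $z$ are linearly independent.

Consider the affine curve
\[
E' : \quad v^2 - \theta(u)v + d_1(u)d_2(u)d_3(u) = 0.
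\]
It is a Weierstrass cubic, so it is geometrically irreducible and has one
point at infinity. Use $\ell_1,\ell_2$ as coordinates on the plane
$z = 1$, and map $E'$ rationally to this plane by
\[
\ell_1 = v/d_1(u), \qquad \ell_2 = (\theta(u)-v)/d_2(u).
\]
Then $\ell_1\ell_2 = d_3(u)$ and $d_1(u)\ell_1+d_2(u)\ell_2 = \theta(u)$.
By \eqref{e:expand}, the image lies in $E$. We recover $u$ from
$d_3(u) = \ell_1\ell_2$, and then $v = d_1(u)\ell_1$, so the map is
birational onto $E$. Thus the projective closure of $E'$ has geometric
genus $1$; it is therefore smooth and isomorphic to $E$ over $\FF_p$.
Counting points gives
\begin{equation}
\label{e:charsum}
\sum_{u \in \FF_p} \chi\bigl(\theta(u)^2-4d_1(u)d_2(u)d_3(u)\bigr) = -a.
\end{equation}
Also, $\theta(u)$ and two of the $d_i(u)$ never vanish together, as
$(u,0)$ would then be a singular point of $E'$.

We claim that, for each $u \in \FF_p$, the number of triples
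$(B_1,B_2,B_3)$ with $\det B_i = d_i = d_i(u)$ and
$\tr(B_1B_2B_3) = \theta = \theta(u)$ is
\begin{equation}
\label{e:triples}
|\SL_2(\FF_p)|^2 \bigl(p^2 + p\,\chi(\theta^2-4d_1d_2d_3)\bigr).
\end{equation}
The problem is invariant under cyclic permutation of the indices. Suppose
first that $d_2d_3 \ne 0$. We choose $B_2$ and $B_3$ freely, and then
choose $B_1B_2B_3$ with trace $\theta$ and determinant $d_1d_2d_3$. The
number of such matrices is $p^2+p$, $p^2-p$ or $p^2$, according as the
characteristic polynomial has distinct roots in $\FF_p$, is irreducible,
or has a repeated root. This gives \eqref{e:triples}.

If at least two of the $d_i$ vanish, then $\theta \ne 0$ and we may assume
that $d_1 = 0$. So $B_1$ is one of the $(p^2-1)(p+1)$ matrices of rank $1$.
These form a single orbit under $\SL_2(\FF_p) \times \SL_2(\FF_p)$, so we
may take $B_1 = \diag(1,0)$. The first row of $B_2$ and the first column of
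$B_3$ must have product $\theta$, which allows $(p^2-1)p$ choices. There are
then $p$ ways to complete each of $B_2$ and $B_3$ with the required
determinant. The total is
$(p^2-1)^2p^3(p+1) = |\SL_2(\FF_p)|^2(p^2+p)$, and the claim is proved.

By \eqref{e:charsum} and \eqref{e:triples}, there are
$|\SL_2(\FF_p)|^2\,p(p^2-a)$ choices for $\xi_3$. Multiplying by
$|\SL_6(\FF_p)|/|\SL_2(\FF_p)|^3$ gives the result.
\end{proof}

To sum over $f$ we use a standard count. Let $a_f$ denote the integer $a$
attached to a smooth ternary cubic form $f$ over $\FF_p$. Then, for any
function $\varphi$,
\begin{equation}
\label{e:cubics}
\sum_f \varphi(a_f) = |\GL_3(\FF_p)|\, \langle \varphi(a) \rangle_p.
\end{equation}
Indeed, fix an elliptic curve $E$. A plane cubic with a marked rational
point, isomorphic to $E$ with its origin, is obtained by choosing one of
the $|E(\FF_p)|$ line bundles of degree $3$ on $E$ and a basis of its
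sections up to a scalar. The group $\Aut E$ acts freely on these choices,
and its orbits correspond to the marked cubics. Each cubic has $p-1$
equations and $|E(\FF_p)|$ choices of marked point. So $E$ accounts for
$|\GL_3(\FF_p)|/|\Aut E|$ forms $f$, each counted with the total weight of
its marked points normalized to $1$. As every smooth cubic over $\FF_p$ has
a rational point, \eqref{e:cubics} follows.

\section{Proof of Theorem \ref{T:main}}
\label{s:proof}

We need to know that traces of Hecke operators are not virtually uniform.
This follows from known properties of Galois representations. Fix a prime
$\ell$, and let $\omega$ be the $\ell$-adic cyclotomic character. To each
normalized eigenform $g \in S_k$, P.~Deligne \cite{De} attaches a
continuous representation
$\rho_g : \mathrm{Gal}(\overline\QQ/\QQ) \to \GL_2(\overline\QQ_\ell)$. It is
unramified outside $\ell$, and its trace at a Frobenius element at
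$p \ne \ell$ is the eigenvalue of $T_p$ on $g$. Forms of level $1$ have no
complex multiplication, so $\rho_g$ is irreducible on every open subgroup,
by K.~Ribet \cite{R}. By G.~Faltings \cite{F}, it is Hodge--Tate at $\ell$
with weights $0$ and $k-1$, where $\omega$ is given weight $1$.

\begin{lem}
\label{L:indep}
The functions $t_k$ with $S_k \ne 0$ are linearly independent over $\QQ(X)$
modulo $\CV$.
\end{lem}

\begin{proof}
Suppose that a non-trivial finite sum $\sum_k r_kt_k$ lies in $\CV$, and
let $M$ and $R_1,\dots,R_u$ be as in the definition of $\CV$. We may assume
that $M$ is Galois and, after clearing denominators, that all $r_k$ and
$R_i$ are polynomials. On $\mathrm{Gal}(\overline\QQ/M)$ consider the
function
\[
\Phi = \sum_k r_k(\omega) \sum_{g \in S_k} \tr \rho_g,
\]
the inner sum being over normalized eigenforms. The product
$\prod_i (\Phi - R_i(\omega))$ vanishes at the Frobenius elements of almost
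all primes of $M$ of degree $1$. By the Chebotarev density theorem it
vanishes identically. Hence it vanishes on the Zariski closure of the image
of $\omega \oplus \bigoplus_g \rho_g$. The identity component of this
algebraic group is irreducible, so one of the factors vanishes on it. Thus
$\Phi = R_i(\omega)$ on an open subgroup, for some $i$.

This is a linear relation among the characters of the irreducible
representations $\omega^e$ and $\omega^e \otimes \rho_g$ of that subgroup.
Choose $k$ and $e$ such that the coefficient of $X^e$ in $r_k$ is non-zero,
and choose an eigenform $g \in S_k$. The Hodge--Tate weights of
$\omega^e \otimes \rho_g$ are $e$ and $e+k-1$, and they determine $e$ and
$k$. So the total coefficient of its character in the relation is a positive
integer multiple of the coefficient of $X^e$ in $r_k$. This contradicts the
linear independence of irreducible characters.
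\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Proposition \ref{P:reduce} and the first paragraph of Section
\ref{s:subgroups}, it suffices to show that $\Theta(n,\cdot) \notin \CV$ for
some $n \ge 1$.

Let $p \ge 17$, and divide the sum in Proposition \ref{P:fourier} according
to type. Proposition \ref{P:types} describes the terms that are not smooth.
The smooth terms are given by \eqref{e:wsmooth}, Proposition
\ref{P:pfaffian} and \eqref{e:cubics}. For all $n \ge 1$ we obtain
\begin{equation}
\label{e:split}
\Theta(n,p) = \kappa(p)
\bigl\langle (p^2-a)(w_0(p)-w_1(p)a)^n \bigr\rangle_p
+ \sum_{R \in \CW} \nu_R(p)\, R(p)^n.
\end{equation}
Here the $\nu_R(p)$ are rational numbers that do not depend on $n$, and
$\kappa \in \QQ(X)$ is the non-zero rational function with
\[
\kappa(p) = \frac{|\SL_6(\FF_p)|}{p^{45}(p^2-1)}.
\]

Define $Q \in \QQ(X)[Y]$ by
\[
Q(Y) = Y^e \prod_{R \in \CW} (Y-R) = \sum_{n \ge 1} q_nY^n,
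\]
where $e \ge 1$ is chosen so that $k = 1+\deg Q$ is even and at least $14$.
Since $w_1 \ne 0$, we can write
\[
(X^2-Y)\, Q(w_0-w_1Y) = \sum_{j=0}^k r_j\, U_j(X,Y),
\]
with $r_j \in \QQ(X)$ and $r_k \ne 0$. Multiply \eqref{e:split} by $q_n(p)$
and sum over $n$. The terms involving the $\nu_R(p)$ cancel, because
$Q(R) = 0$ for $R \in \CW$. So for almost all $p$ we have
\[
\sum_{n \ge 1} q_n(p)\, \Theta(n,p)
= \kappa(p) \sum_{j=0}^k r_j(p)\, \langle U_j(p,a) \rangle_p.
\]
By \eqref{e:trace}, the right-hand side is congruent modulo $\CV$ to
\[
-\kappa\,(r_2t_4 + r_4t_6 + \dots + r_kt_{k+2}).
\]
We have $\kappa r_k \ne 0$ and $S_{k+2} \ne 0$, so this function is not in
$\CV$, by Lemma \ref{L:indep}. Therefore $\Theta(n,\cdot) \notin \CV$ for
some $n$ with $1 \le n < k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:conj}]
Let $\Gamma = H(\CO_K)$, and suppose that
$\zeta_{\Gamma,p}(s) = W(p,p^{-s})$ for all $p$ in an infinite set. Write
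$W = W_1/W_2$ with $W_1,W_2 \in \QQ[X,Y]$ coprime. Then $W_2(X,0) \ne 0$,
for otherwise $W(p,Y)$ would have a pole at $Y = 0$ for almost all $p$.
Hence $W \in \QQ(X)[[Y]]$, and its coefficient of $Y^m$ takes the value
$a_{p^m}(\Gamma)$ at almost all primes of the set. So finite uniformity on
the completely split primes would contradict Theorem \ref{T:main}. In a
Galois field these are the unramified primes of inertia degree $1$, which
gives the last assertion.
\end{proof}

We end with two illustrations of the formulas used above.

\begin{exmps}
(i). Let $n = 1$. There is one subgroup $C$ of each order $p^b$, and a
lattice is $C$-isotropic precisely when its index is divisible by $p^b$. So
\eqref{e:zeta} gives
\begin{align*}
\sum_{m \ge 0} \sigma_m(1,p)\,t^m
&= \sum_{r \ge 0} (1+p+\dots+p^r)\,t^r \sum_{b=0}^r (p^2t)^b \\
&= \frac{1-p^3t^3}{(1-t)(1-pt)(1-p^2t^2)(1-p^3t^2)},
\end{align*}
which is the formula for $H(\ZZ)$ in \cite{GSS}. For $b = 1$ we have
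$P_C(t) = (1+p)t-pt^2$. Its value at $t = p^{-2}$ is $p^{-1}+p^{-2}-p^{-3}$,
the probability that a $2 \times 2$ matrix over $\FF_p$ is singular, as
Lemma \ref{L:PC}(ii) requires.

(ii). The polynomial averaged in \eqref{e:split} has degree $n+1$ in $a$. So
by \eqref{e:trace}, the contribution of the smooth type to $\Theta(n,p)$ is
a rational function of $p$ when $n \le 8$. For $n = 9$ the leading
coefficient is $w_1(p)^9$, and the contribution is a rational function of
$p$ minus
\[
\kappa(p)\, w_1(p)^9\, \tau(p),
\]
where $\tau(p) = t_{12}(p)$ is Ramanujan's function.
\end{exmps}

\end{document}
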